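# Arithmetic modularity and the full arithmetic Siegel–Weil formula for compact unitary Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kudla's modularity conjecture for arithmetic special cycles, in every codimension, on smooth integral models of unitary Shimura varieties over totally real fields $F\ne\mathbb Q$. For a class of models of unbounded dimension with good reduction everywhere, we deduce the full arithmetic Siegel–Weil formula, including the singular Fourier coefficients of every rank.

## 1. Introduction

Kudla [Ku] conjectured that special cycles on integral models of Shimura varieties, completed by Green currents, are the Fourier coefficients of a modular form with values in an arithmetic Chow group. He also conjectured that in top codimension the degree of this form is the central derivative of an Eisenstein series. The arithmetic inner product formula of Li and Liu [LL1, LL2] works around both conjectures: it uses Beilinson's height, and test functions that remove the singular coefficients. Here we prove the two conjectures themselves, in the settings below.

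### 1.1. Results

Let $F$ be totally real of degree $d\ge2$, let $E/F$ be a CM extension, and put $O=O_E$. Let $V$ be a hermitian space of dimension $n\ge2$, of signature $(n-1,1)$ at one real place and $(n,0)$ at the others. Hermitian forms are conjugate-linear in the first variable. Let $\Lambda\subset V$ be a lattice with $(y,y)\in\mathfrak d_F^{-1}$ for $y\in\Lambda$. Let $\Lambda^\vee$ be its dual for $\mathrm{Tr}_{E/\mathbb Q}(\,,)$, and put $D=\Lambda^\vee/\Lambda$.

Let $\mathcal X\to S$ be the Rapoport–Smithling–Zhang model [RSZ] of the associated Shimura variety, in one of two cases. In both it is smooth and proper of relative dimension $n-1$.

**(I) Good reduction away from the level.** The data $E,V,\Lambda$ are arbitrary. The level is any compact open subgroup that stabilizes $\Lambda$ and acts trivially on $D$. The base $S$ is the spectrum of the ring of integers of the reflex field, with the following primes inverted: $2$, the primes ramified in $E$, those dividing $|D|$, and those at which the level is not the full stabilizer.

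**(II) Good reduction everywhere.** Here $E=Fk$, where $k$ is an imaginary quadratic field in which $2$ and all primes dividing $\mathrm{disc}(F)$ split. The auxiliary CM type is induced from $k$. We take $\Lambda=\Lambda^\vee$, the level is its stabilizer, and $S=\operatorname{Spec}O_E$. Such a lattice exists exactly when $d$ is odd and $n\equiv2\pmod 4$. At ramified places $\mathcal X$ is the exotic smooth model studied in [LL2].

Let $\mathfrak H_r$ be the product of $d$ hermitian upper half-spaces of genus $r$. For $\boldsymbol\tau\in\mathfrak H_r$ write $\mathbf v=\operatorname{Im}\boldsymbol\tau$ and $q^T=e(\operatorname{tr}T\boldsymbol\tau)$, where $e(z)=\exp(2\pi i\sum_\sigma z_\sigma)$. In §2 we define classes
$$\widehat Z(T,\mu;\mathbf v)\in\widehat{\mathrm{CH}}{}^r(\mathcal X)_{\mathbb C},\qquad T\in\mathrm{Herm}_r(E),\ \mu\in D^r .$$
For nonsingular $T$ they are the virtual Kudla–Rapoport cycles with the Garcia–Sankaran Green currents. For a function $f$ on $D^r$ put
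$$\widehat\Theta_r(\boldsymbol\tau;f)=\sum_{T,\mu}f(\mu)\,\widehat Z(T,\mu;\mathbf v)\,q^T .$$
Let $\rho$ be the finite Weil representation, and let $j(\gamma,\boldsymbol\tau)=\prod_\sigma\det(c_\gamma\boldsymbol\tau+d_\gamma)_\sigma$. A smooth function $G(\boldsymbol\tau;f)$, linear in $f$, is called *modular* if
$$G(\gamma\boldsymbol\tau;\rho(\gamma)f)=j(\gamma,\boldsymbol\tau)^nG(\boldsymbol\tau;f)\qquad(\gamma\in \mathrm{SU}_{r,r}(O_F)).$$

**Theorem A (arithmetic modularity).** *In cases (I) and (II), and for every $1\le r\le n$, the series $\widehat\Theta_r$ is modular. Precisely, there is an identity of Fourier series*
$$\widehat\Theta_r=\sum_{i=1}^mG_i\,z_i+a(\vartheta).$$
*Here $z_i\in\widehat{\mathrm{CH}}{}^r(\mathcal X)_{\mathbb C}$, the $G_i$ are modular, $\vartheta$ is modular with values in smooth $(r-1,r-1)$-forms, and $a(\vartheta)$ is the class of $(0,\vartheta)$.*

In case (II), let $\mathcal E(\boldsymbol\tau,s)$ be the Siegel Eisenstein series of weight $n$ and level one on $\mathrm U_{n,n}$, with centre $s=0$ (see §2.5). It vanishes at $s=0$.

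**Theorem B (full arithmetic Siegel–Weil formula).** *In case (II),*
$$\sum_{T\in\mathrm{Herm}_n(E)}\widehat{\deg}\,\widehat Z(T;\mathbf v)\,q^T=\kappa\cdot\frac{d}{ds}\Big|_{s=0}\mathcal E(\boldsymbol\tau,s),$$
*where $\kappa\neq0$ is the volume constant in the known identity for nonsingular $T$.*

The singular coefficients in Theorem B compute the heights of the arithmetic special cycles of every dimension. The coefficient $T=0$ computes the arithmetic volume of $\mathcal X$. We do not treat $F=\mathbb Q$, fibres of bad reduction, or orthogonal groups.

### 1.2. Previous results

*Modularity.* In the Chow group of the generic fibre, modularity was proved by Bruinier and Raum [BR] for orthogonal groups over $\mathbb Q$. For unitary groups it was proved by Raum [Ra], building on Liu [Liu]; see also Pollack [Po]. Howard and Madapusi [HM] treated integral models of orthogonal Shimura varieties over $\mathbb Q$, without Green currents.

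In arithmetic Chow groups, modularity was known on Shimura curves [KRY] and for divisors; for unitary groups see [BHKRY] and Qiu [Qi]. In higher codimension, Sankaran [Sa] showed that individual Fourier–Jacobi coefficients are Jacobi forms, on the generic fibre of orthogonal Shimura varieties. The general statement is recorded as Conjecture 6.1 in the survey [BZ].

*The arithmetic Siegel–Weil formula.* The nonsingular coefficients are due to Li and Zhang [LZ], Li and Liu [LL2], Liu [Liu], and Garcia and Sankaran [GaS]. The last paper also treats the archimedean part of the singular coefficients. Chen [Ch] proved the case of corank one for $F=\mathbb Q$, and arithmetic volumes were computed in [BH] and [Gu]. The full formula was known only in dimension at most two. The first example beyond curves, the product of two modular curves, is due to Chen and Zhu [CZ].

### 1.3. Method

In §3 we express each Fourier–Jacobi coefficient through hermitian line bundles on a special cycle. The archimedean part follows an idea of [Sa], and the finite part refines Howard's linear invariance [Ho].

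In §4 we show that these line bundles form a Jacobi form. On vertical curves we specialize the elliptic variable to torsion points, so no information about the components of special cycles is needed. The remaining ambiguity is one real constant in each coefficient, as in [MZ] and [Qi]. We reduce it to Shimura curves by the embedding trick of [YZZ] and [HM], and remove it by comparing weights.

In §5 we prove convergence. We adapt Pollack's recursion on Fourier coefficients [Po] to non-holomorphic series, using pseudoconcavity in the sense of Andreotti and Grauert.

Theorem B then follows because there are no singular forms of weight $n$ and genus $n$.

Throughout, "converges" means absolutely and locally uniformly. The letters $c,C,A$ denote positive constants that may change from line to line.

## 2. Arithmetic special cycles

### 2.1. The models

The stack $\mathcal X$ carries abelian schemes $A_0$ and $A$ with $O$-action, of dimensions $d$ and $nd$. For a connected $\mathcal X$-scheme $Y$, define the module $L(Y)$ of special homomorphisms as follows.

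- In case (I) it consists of the $O$-linear quasi-homomorphisms $A_0\to A$ that lie in $\Lambda^\vee$ at the inverted primes and are integral elsewhere.
- In case (II) write $\mathfrak d_FO=\mathfrak e\bar{\mathfrak e}$. Put $L=\mathfrak e^{-1}\mathrm{Hom}_O(A_0,A)$, and divide the usual hermitian form by $|\mathrm{disc}(k)|$.

We use the following standard facts; see [KR], [RSZ], [LZ] and [LL2].

**(M1)** The form on $L(Y)$ is totally positive definite, with values in a fixed fractional ideal. There is a class map $L(Y)\to D$ compatible with the forms. Let $M$ be a projective $O$-module of finite rank with a hermitian form $T$, and let $\mu\in\mathrm{Hom}(M,D)$. The maps $x:M\to L$ of form $T$ and class $\mu$ are represented by a finite unramified $\mathcal X$-stack $\mathcal Z(M)=\mathcal Z(M,T,\mu)$.

**(M2)** There is a line bundle $\mathcal Q$ on $\mathcal X$ such that the obstruction to lifting $y\in L$ across a square-zero ideal $J$ is a section of $J\otimes\mathcal Q$. This section is $O$-linear in $y$.

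Indeed, by Grothendieck–Messing theory the obstruction is an $O$-linear map $\mathrm{Fil}\,H_1^{\rm dR}(A_0)\to J\otimes\operatorname{Lie}A$. In case (I) take $\mathcal Q=\mathrm{Hom}_O(\mathrm{Fil},\operatorname{Lie}A)$. In case (II) let $\epsilon$ generate the kernel of $O_k\otimes\mathcal O_S\to\mathcal O_S$. Then $\mathrm{Fil}=\epsilon H_1^{\rm dR}(A_0)$, so the obstruction takes values in $\epsilon\operatorname{Lie}A$. This is a line subbundle by the wedge and spin conditions, and we take $\mathcal Q=\mathrm{Hom}_O(\mathrm{Fil},\epsilon\operatorname{Lie}A)$; compare [Ho] and [LL2, §2.4]. Conjugating the action on $L$ if necessary, we arrange that $O$ acts on $\mathcal Q$ through the structure map.

**(M3)** Let $X_\infty$ be the union of the complex fibres, one for each archimedean place of the base. A component above the real place $\sigma$ of $F$ is a compact quotient $\Gamma\backslash\mathbb D$. It is attached to a lattice locally isometric to $\Lambda$ at all finite places, in a space that is indefinite only at $\sigma$. We again write $\Lambda\subset V$ for these; note that $V$ is anisotropic. The domain $\mathbb D$ consists of the negative lines $z\subset V_\sigma$. We have $\mathcal Q_z=V_\sigma/z^\perp$ and $L_z=\Lambda^\vee\cap z^\perp$. The obstruction in (M2) is given by the section $s_y$ of $\mathcal Q$ defined by $y$.

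### 2.2. Virtual classes

Let $I$ be the local ideal of $\mathcal Z(M)$. Applied to its first infinitesimal neighbourhood, (M2) gives a surjection $\mathcal Q^{-1}\otimes M\to I/I^2$, functorial in $M$.

**Lemma 2.1.** *Let $M=\mathfrak a$ be a fractional ideal and $T\ne0$. Étale locally on $\mathcal X$, the stack $\mathcal Z(M)$ is a disjoint union of Cartier divisors $Z(\mathfrak ay)$, with normal bundle $\mathcal Q\otimes\mathfrak a^{-1}$. It is flat over $S$.*

*Proof.* The ideal $I$ is principal by Nakayama's lemma and nonzero by (M3). This gives the first assertion.

Suppose that a reduced irreducible component $Y$ lies over a closed point with uniformizer $\varpi$. Then $Y$ is finite étale over a component of the fibre. The local equations along $Y$ are $\varpi^mh$ with $h|_Y\neq0$, and the functions $h$ define a nonzero section of $\mathcal Q|_Y$. But $\mathcal Q$ is anti-ample on the generic fibre. So it has negative degree, with respect to a polarization, on each component of each fibre. This is a contradiction. ∎

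For nondegenerate $T$, the normal cone of $\mathcal Z(M)$ lies in $\mathcal Q\otimes M^\vee$. Define $[\mathcal Z(M)]^{\rm vir}$ by intersecting this cone with the zero section. We use the intersection theory of [Fu, Ch. 6, 14, 20], extended to stacks and unramified morphisms as in [Vi]. By multiplicativity of the localized top Chern class:

**(V)** If $M=\bigoplus M_i$ with each $M_i$ of rank one, then $[\mathcal Z(M)]^{\rm vir}$ is the part supported on $\mathcal Z(M)$ of the refined intersection of the divisors $\mathcal Z(M_i)$, taken in any order.

So this is the usual derived special cycle; compare [Ma]. The generic fibre of $\mathcal Z(M)$ is smooth of the expected dimension. Hence a cycle on $\mathcal Z(M)$ representing the class is unique up to rational equivalences on vertical subvarieties.

### 2.3. Green forms

For $y\in V_\sigma$ put $R(y)=4\pi|(y_z,y_z)|$, where $y_z$ is the projection to $z$. Metrize $\mathcal Q$ by $\|s_y\|^2=e^{\gamma_0}R(y)$, where $\gamma_0$ is Euler's constant. Let $\Omega$ be the Chern form. Put
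$$\nu(y)=e^{-R(y)},\qquad \xi(y)=\int_1^\infty\nu(\sqrt s\,y)\frac{ds}s,\qquad \varphi(y)=e^{-R(y)}\bigl(\Omega+B(y)\bigr),$$
where $B(y)=\frac i{2\pi}\,\partial R\wedge\bar\partial R/R$. The form $B(y)$ is smooth and hermitian in $y$, and $B(y)^2=0$. Direct differentiation gives
$$s\frac d{ds}\varphi(\sqrt s\,y)=-dd^c\nu(\sqrt s\,y).$$
Thus $\xi(y)$ is Kudla's Green function for $\mathbb D_y=\{s_y=0\}$, and its curvature is the Kudla–Millson form $\varphi(y)$. Since $\xi=-\log R-\gamma_0+O(R)$, we obtain:

**(Ad)** If $\mathcal O(\mathbb D_y)$ is metrized by $\xi(\sqrt v\,y)$, its restriction to $\mathbb D_y$ is isometric to $\mathcal Q_v:=(\mathcal Q,v\|\cdot\|^2)$, through the isomorphism of Lemma 2.1.

For $x=(x_1,\dots,x_r)\in V_\sigma^r$, let $T(x)$ be the Gram matrix. Put $R(x)=\sum R(x_i)$, $B(x)=\sum B(x_i)$ and
$$\varphi(x)=\bigwedge_i\varphi(x_i),\qquad \nu_i(x)=\nu(x_i)\bigwedge_{l\ne i}\varphi(x_l),\qquad \nu(x)=\sum_i\nu_i(x).$$
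Expanding the products gives
$$\varphi(x)=e^{-R(x)}\sum_l\Omega^{r-l}\frac{B(x)^l}{l!},\qquad \nu(x)=e^{-R(x)}\sum_{l<r}(r-l)\Omega^{r-1-l}\frac{B(x)^l}{l!}.$$
So both forms are invariant under $\mathrm U(r)$. For invertible $T(x)$, the Green form of [GaS] is
$$g(x)=\int_1^\infty\nu(\sqrt s\,x)\frac{ds}s .$$

Fix a compact set $\mathcal F\subset\mathbb D$ that surjects onto $\Gamma\backslash\mathbb D$. For $s\ge1$ we have
$$\|\nu_i(\sqrt s\,x)\|_{L^1(\mathcal F)}\le \frac Cs\,(1+\|x\|)^{2r}\,(1+\|T(x)^{-1}\|)^r\,\max_{\mathcal F}e^{-R(x)}.\tag{2.1}$$
To see this, note that $|\nu_i(\sqrt s\,x)|\le C(1+s\|x\|^2)^{r-1}e^{-sR(x)}$. It therefore suffices to show that $\int_{\mathcal F}e^{-sR(x)/2}\le C(H/s)^r$, where $H=1+\|T(x)^{-1}\|$. If $T(x)$ has a negative eigenvalue, then $R(x)\ge4\pi/H$. If $T(x)>0$, then $R(x)\ge R(x_0)/H$ for an orthonormal frame $x_0$ with the same span. In that case $R(x_0)\ge c\operatorname{dist}(z,\mathbb D_x)^2$, and $\mathbb D_x$ is totally geodesic of codimension $r$. In both cases the bound follows.

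In particular $g(x)$ is locally integrable. The sections $s_{x_i}$ are transverse, so $\varphi(\sqrt s\,x)\to\delta_{\mathbb D_x}$. Hence $dd^cg(x)+\delta_{\mathbb D_x}=\varphi(x)$.

On $\mathcal F$, for $x\in V^r\otimes_{\mathbb Q}\mathbb R$, the majorant inequality reads
$$2\pi\operatorname{Tr}_{F/\mathbb Q}\operatorname{tr}T(x)+R(x)\ge c\|x\|^2.\tag{2.2}$$
For $x$ in a fixed lattice, fixed $m$, and $H\geq1$, it implies
$$\sum_{T(x)=T}(1+\|x\|)^m\max_{\mathcal F}e^{-R(x)/H}\le C(H+\|T\|)^A,\tag{2.3}$$
as one sees on replacing $H$ by $H+\|T\|$.

### 2.4. The arithmetic classes

Let $\widehat{\mathrm{CH}}{}^r_{\mathcal D}$ be the complexification of the following space. Take pairs $(Z,g)$, with $Z$ a real cycle of codimension $r$ and $g$ any real $(r-1,r-1)$-current on $X_\infty$. Divide by the real span of the principal pairs and by $\operatorname{im}\partial+\operatorname{im}\bar\partial$. The group $\widehat{\mathrm{CH}}{}^r(\mathcal X)_{\mathbb C}$ is the subspace on which the curvature $dd^cg+\delta_Z$ is smooth. Hermitian line bundles act by the commuting operators [GiS]
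$$\hat c_1(\mathcal L)\cap(Z,g)=\bigl(\operatorname{div}s,\ -\log\|s\|^2\delta_Z+c_1(\mathcal L)\wedge g\bigr).$$
A *smooth functional* is a linear form $\lambda$ on $\widehat{\mathrm{CH}}{}^r_{\mathcal D}$ with $\lambda(a(g))=\int g\wedge\chi$ for some smooth closed form $\chi$. The arithmetic degree is an example.

Let $\mathbf v=(\mathbf v_\sigma)$ be a family of hermitian metrics on the spaces $M^\vee_\sigma$. For $x\in V\otimes M^\vee$, let $x_{\mathbf v}\in V_\sigma^r$ be its coordinate vector in an orthonormal basis. For $M=O^r$ this is $x\mathbf v_\sigma^{1/2}$. Sums $\sum_x$ run over the maps $M\to\Lambda^\vee$ of form $T$ and class $\mu$.

**Definition 2.2.** If $T$ is nondegenerate, put
$$\widehat Z(M,T,\mu;\mathbf v)=\Bigl([\mathcal Z(M)]^{\rm vir},\ \sum_xg(x_{\mathbf v})\Bigr).$$
For $M=0$ this means $([\mathcal X],0)$. If $T$ has radical $M_0$ of rank $m>0$, put
$$\widehat Z(M,T,\mu;\mathbf v)=\hat c(M_0)\cap\widehat Z(M/M_0,T,\mu;\mathbf v),\qquad \hat c(M_0)=\hat c_1(\mathcal Q)^{m-1}\hat c_1(\mathcal Q\otimes\det M_0^\vee).$$
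Here $(M/M_0)^\vee$ has the induced metric and $M_0^\vee$ the quotient metric. The class is zero if $\mu(M_0)\ne0$.

The operator $\hat c(M_0)$ is the top Chern class of the excess bundle $\mathcal Q\otimes M_0^\vee$. The determinant plays the role of the logarithmic correction terms in [KRY] and [GaS].

The definition depends only on the isomorphism class of $(M,T,\mu,\mathbf v)$. The curvature is $\sum_x\varphi(x_{\mathbf v})$ for every $T$. The classes of §1 are those with $M=O^r$.

By Dirichlet's unit theorem, $\hat c_1(\det M_0^\vee)=a(e_0)$ for a real constant $e_0$ proportional to its arithmetic degree. Thus
$$\hat c(M_0)=\hat c_1(\mathcal Q)^m+e_0\,\hat c_1(\mathcal Q)^{m-1}a(1).\tag{2.4}$$
Since $a(1)^2=0$, the operator $\hat c$ is multiplicative in exact sequences.

### 2.5. Two quoted theorems

**(Q1) Divisors on the generic fibre** [Liu, Theorem 3.5]. For every Schwartz function on $V(\mathbb A_f)$, the generating series of special divisors, with constant term given by $\mathcal Q$, is modular in the Picard group. That is, every linear functional takes it to a convergent holomorphic Hilbert modular form of weight $n$, equivariantly for the Weil representation of $\mathrm{SL}_2(F)$.

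Now assume (II). Let $\mathcal E(g,s)$ be the Eisenstein series of $\mathrm U_{n,n}$ attached to the standard section of the unitary induction of $|\det|_E^s$ from the Siegel parabolic. The section has value $1$ at the identity, is fixed by the stabilizer of $\widehat O^{2n}$, and has the weight of the Gaussian at infinity. For a lattice $M\subset E^n$ with $\widehat M=b\widehat O^n$, put
$$\mathcal E_M(\boldsymbol\tau,s)=|\det b|_E^{-n/2}\,\mathrm N(\det\mathbf v)^{-n/2}\,\mathcal E(g_{\boldsymbol\tau}m(b),s).$$
The series in Theorem B is the case $M=O^n$. Write $\mathcal E'_{M,T}$ for the $T$-th Fourier term of the derivative at $s=0$.

**(Q2) Nonsingular coefficients.** There is a constant $\kappa\ne0$ such that for all $M$ and all nonsingular $T$,
$$\widehat{\deg}\,\widehat Z(M,T;\mathbf v)\,q^T=\kappa\,\mathcal E'_{M,T}(\boldsymbol\tau).$$

We recall where this is proved. Both sides vanish unless the incoherent space represents $T$ at all places but one. At that place, uniformization writes the left side as a local intersection number times an orbital integral. The local number equals the derivative of the local Whittaker function:

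- at inert places, by [LZ, Theorem 1.2.1];
- at ramified places, by the main theorem of [LL2, §2.1];
- at archimedean places, by [Liu, §4] or [GaS].

The global deduction, with one constant for all places, is in [LZ, §§13–15], in the proofs of [LL1, Propositions 8.1 and 10.1], and in [LL2, §4.5]. These arguments treat each nonsingular $T$ separately.

Let $\bar\partial_\sigma$ be the $\bar\partial$-operator in the variable $\boldsymbol\tau_\sigma$. The lowering operators at $\sigma$ annihilate the section above at $s=0$. Siegel Eisenstein series are holomorphic at $s=0$ [Ta]. Hence $\bar\partial_\sigma\bar\partial_{\sigma'}\mathcal E_M=O(s^2)$, and
$$\bar\partial_\sigma\bar\partial_{\sigma'}\mathcal E'_{M,T}=0\qquad(\sigma\ne\sigma').\tag{2.5}$$
The same equation holds for $\widehat{\deg}\,\widehat Z(M,T;\mathbf v)q^T$, because the current above $\sigma$ depends only on $\mathbf v_\sigma$.

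## 3. The Fourier–Jacobi expansion

### 3.1. Dependence on the metric

Fix an orthonormal basis of $M_\sigma^\vee$, and write $x_{\mathbf v}=(x_i)$. For $s\in\mathbb R_{>0}^r$ let $\mathbf v(s)$ be the metric with $x_{\mathbf v(s)}=(\sqrt{s_i}\,x_i)$. Consider the one-form
$$\eta=\sum_i\sum_x\nu_i(x_{\mathbf v(s)})\frac{ds_i}{s_i},$$
with values in smooth forms modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$. It is closed, because $f_1dd^cf_2-f_2dd^cf_1\in\operatorname{im}\partial+\operatorname{im}\bar\partial$ for smooth functions $f_1,f_2$. The primitives have Gaussian decay and can be summed over $x$.

On a compact Kähler manifold, $\operatorname{im}\partial+\operatorname{im}\bar\partial$ is weakly closed in the space of currents. So we may pass to weak limits in congruences.

**Lemma 3.1.** *For every $T$, we have $\widehat Z(\mathbf v(s))-\widehat Z(\mathbf v(s'))=a\bigl(\int_s^{s'}\eta\bigr)$.*

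*Proof.* For nondegenerate $T$, the Green current at $s$ is the integral of $\eta$ along the ray from $s$ to infinity. The integral from $ts$ to $ts'$ tends to zero as $t\to\infty$, by (2.1) and (2.3). This gives the claim.

Suppose the radical has rank $m>0$. It is enough to compare derivatives in $s_1$ at $s=1$. Let $p\in[0,1]$ be the squared length of the projection of the first basis vector to $(M/M_0)^\vee$. Every $x$ kills $M_0$, since $V$ is anisotropic. After a unitary change of the other basis vectors,
$$x_{\mathbf v}=(\sqrt p\,x_1',\ \sqrt{1-p}\,x_1',\ x_2',\dots,x'_{r-m},\ 0,\dots,0),$$
where $x'$ is the coordinate vector for $M/M_0$. Therefore
$$\nu_1(x_{\mathbf v})=p\,\nu_1(x')\,\Omega^m+(1-p)\,\varphi(x')\,\Omega^{m-1}.$$
This also holds when $M_0=M$, with $p=0$.

On the other side, the metric on $(M/M_0)^\vee$ is multiplied by $1+(s_1-1)p$ in the first direction. The squared norm on $\det M_0^\vee$ is multiplied by $s_1/(1+(s_1-1)p)$. The logarithmic derivatives are $p$ and $1-p$, so Definition 2.2 produces the same two terms. ∎

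Two metrics can be diagonalized simultaneously. Put $H(\mathbf v)=1+\|\mathbf v\|+\|\mathbf v^{-1}\|$. For a fixed lattice $M\subset E^r$ and a smooth functional $\lambda$, Lemma 3.1 and (2.3) give
$$|\lambda\widehat Z(T,\mu;\mathbf v)-\lambda\widehat Z(T,\mu;\mathbf v')|\le C\bigl(\|T\|+H(\mathbf v)+H(\mathbf v')\bigr)^A.\tag{3.1}$$

### 3.2. Line bundles on a special cycle

Let $M=M_1\oplus\mathfrak a$, with $\mathfrak a$ a fractional ideal. Fix a nondegenerate form $T_1$ and a class $\mu_1$ on $M_1$, and put $U=M_1\otimes E$. An extension $T$ of $T_1$ is given by a pair $(t,u)$. Here $t$ is the norm of $1\in\mathfrak a\otimes E$, and $u\in U$ is its orthogonal projection. Put
$$\delta=t-(u,u).$$
The form $T$ is degenerate exactly when $\delta=0$. A map $M\to L$ is a pair $(x,y)$ with $y\in\mathfrak a^{-1}L$. We say that $y$ has *type* $(t,u,\mu)$ if $(x,y)$ has form $T$ and $y$ has class $\mu\in\mathrm{Hom}(\mathfrak a,D)$.

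For totally positive $v\in F\otimes\mathbb R$, define a hermitian line bundle $\mathcal L(t,u,\mu;v)$ on $\mathcal Z(M_1)$ as follows. Near a geometric point it is the pullback of $\bigotimes_y\mathcal O(Z(\mathfrak ay))$, where $y$ runs over the special homomorphisms of type $(t,u,\mu)$ at that point. These bundles glue, since the type is locally constant on $\mathcal Z(M_1)\times_{\mathcal X}\mathcal Z(\mathfrak a)$. The metric on $\mathbb D_x$ is the restriction of the metric given by $\sum_y\xi(\sqrt v\,y)$, summed over lattice vectors of this type. For $(t,u,\mu)=0$ we instead put $\mathcal L=\mathcal Q_v\otimes\mathfrak a^{-1}$.

Every metric on $M^\vee$ is uniquely of the form
$$\|(l,l')\|^2_{\mathbf v}=\|l\|^2_{\mathbf v_1}+v\,|l'+l(\alpha)|^2,\qquad\alpha\in U_{\mathbb R}.$$
In these terms $(x,y)_{\mathbf v}=(x_{\mathbf v_1},\sqrt v(y+x\alpha))$.

**Proposition 3.2.** *For all $(t,u,\mu)$,*
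$$\widehat Z(M,T,(\mu_1,\mu);\mathbf v)=\hat c_1(\mathcal L(t,u,\mu;v))\cap([\mathcal Z(M_1)]^{\rm vir},0)+a\Bigl(\sum_{(x,y)}g(x_{\mathbf v_1})\wedge\varphi(\sqrt v(y+x\alpha))\Bigr).$$

*Proof.* Write $(x',y')=(x,y)_{\mathbf v}$.

*The case $\delta\ne0$.* By (V), the first term on the right is represented by $([\mathcal Z(M)]^{\rm vir},\sum\xi(y')\delta_{\mathbb D_x})$. Here we use that $s_{y+x\alpha}=s_y$ on $\mathbb D_x$.

Since $\eta$ is closed, we may integrate it by scaling first $x'$ and then $y'$. Thus $\sum\int_1^s\nu(\sqrt{s'}(x',y'))\,ds'/s'$ is congruent to
$$\sum\int_1^s\nu(\sqrt{s'}x')\frac{ds'}{s'}\wedge\varphi(y')+\sum\varphi(\sqrt s\,x')\int_1^s\nu(\sqrt{s'}y')\frac{ds'}{s'}.$$
Let $s\to\infty$. The first sum tends to $\sum g(x')\wedge\varphi(y')$ by (2.1).

For the second sum, near $\mathbb D_{x'}\cap\mathbb D_{y'}$ the sections defined by $x'$ and $y'$ are part of a coordinate system $(w,w_r,\dots)$. The first factor is $O(s^{r-1}e^{-cs|w|^2})$ and tends to $\delta_{\mathbb D_x}$. The second factor increases to $\xi(y')=O(1+|\log|w_r||)$. So each term tends to $\xi(y')\delta_{\mathbb D_x}$. The tails of the sum are uniformly small, by (2.2) applied separately to $x'$ and $y'$. This proves the formula.

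*The case $\delta=0$.* Put $\mathfrak b=\{b\in E:bu\in M_1\}$. The radical is isomorphic to $\mathfrak a\cap\mathfrak b$, and the quotient is $M'=M_1+\mathfrak au\subset U$. If the class $(\mu_1,\mu)$ does not factor through $M'$, all three terms vanish. So assume that it does.

Replace $\mathbf v_1$ by $s\mathbf v_1$, apply Lemma 3.1, and let $s\to\infty$. The integral of $\eta$ tends to the last term of the formula. The Green current for $M'$ tends to zero by (2.1). The quotient metric on $(\mathfrak a\cap\mathfrak b)^{-1}$ tends to $v|\cdot|^2$. It remains to prove
$$\hat c_1(\mathcal L)\cap([\mathcal Z(M_1)]^{\rm vir},0)=\hat c_1\bigl(\mathcal Q_v\otimes(\mathfrak a\cap\mathfrak b)^{-1}\bigr)\cap([\mathcal Z(M')]^{\rm vir},0).\tag{3.2}$$
For $u=0$ this is the definition of $\mathcal L$. Both sides vanish unless $T_1$ is totally positive definite.

Suppose then that $u\neq0$, and put $\mathfrak c=\mathfrak a+\mathfrak b$. Choose $M_2$ with $M_1=\mathfrak bu\oplus M_2$. Then $M'=\mathfrak cu\oplus M_2$. Let $Z_{\mathfrak a},Z_{\mathfrak b},Z_{\mathfrak c}$ be the divisors attached to $\mathfrak au,\mathfrak bu,\mathfrak cu$. Near a point of $Z_{\mathfrak c}$, the local equations of their corresponding branches satisfy
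$$(f_{\mathfrak a},f_{\mathfrak b})=(f_{\mathfrak c}),\qquad f_{\mathfrak b}=hf_{\mathfrak c}.$$
By the linearity in (M2), the function $h$ generates the ideal $\mathfrak b\mathfrak c^{-1}$ on $Z_{\mathfrak c}$.

Write $[Z_{\mathfrak b}]=[Z_{\mathfrak c}]+[Z']$, where the residual divisor $Z'$ is given near $Z_{\mathfrak c}$ by $h=0$. We have $(h,f_{\mathfrak a})=(h,f_{\mathfrak c})$. This ideal defines a complete intersection of codimension two, because $Z_{\mathfrak c}$ is flat. Hence, as vertical cycles,
$$Z_{\mathfrak a}\cdot[Z']=\operatorname{div}(\mathfrak b\mathfrak c^{-1})\cdot[Z_{\mathfrak c}].\tag{3.3}$$

Let $\mathsf G$ denote refined intersection with the divisors of a decomposition of $M_2$, followed by restriction to the part with form $T_1$. By (V),
$$[\mathcal Z(M_1)]^{\rm vir}=\mathsf G[Z_{\mathfrak b}]=[\mathcal Z(M')]^{\rm vir}+\mathsf G[Z'].$$
The only possible vector of type $(t,u,\mu)$ is $y=x(u)$. So on $\mathcal Z(M')$ we have $\mathcal L=\mathcal Q_v\otimes\mathfrak a^{-1}$, by Lemma 2.1 and (Ad). On the generic fibre of $Z'$, the canonical section of $\mathcal L$ has norm one. Since Gysin maps commute, (3.3) gives
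$$\hat c_1(\mathcal L)\cap(\mathsf G[Z'],0)=\hat c_1(\mathfrak c\mathfrak b^{-1})\cap([\mathcal Z(M')]^{\rm vir},0).$$
Finally $\mathfrak a^{-1}\mathfrak c\mathfrak b^{-1}=(\mathfrak a\cap\mathfrak b)^{-1}$, which proves (3.2). ∎

## 4. Jacobi forms

Keep the notation of §3.2. Use coordinates $(\tau_1,\tau,\alpha,\beta)\in\mathfrak H_{r-1}\times\mathfrak H_1\times U_{\mathbb R}^2$ on $\mathfrak H_r$, defined by
$$\boldsymbol\tau=\begin{pmatrix}\tau_1+\frac12(\alpha w+z\alpha^*)&z\\ w&\tau\end{pmatrix},\qquad z=\alpha\tau+\beta,\quad w=\tau\alpha^*+\beta^*.$$
Then $\mathbf v_1=\operatorname{Im}\tau_1$, $v=\operatorname{Im}\tau$, and $q^T=e(\operatorname{tr}T_1\tau_1)\,e_{t,u}$, where
$$e_{t,u}=e\bigl((\delta+(u+\alpha,u+\alpha))\tau+2\operatorname{Re}(u+\tfrac12\alpha,\beta)\bigr).$$
An element $\gamma$ of the lower right $\mathrm{SL}_2$ fixes $\tau_1$ and sends $(\tau,\alpha,\beta)$ to $(\gamma\tau,(\alpha,\beta)\gamma^{-1})$.

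Let $\Gamma_{\mathfrak a}\subset\mathrm{SL}_2(F)$ consist of the matrices with integral diagonal, upper right entry in $\mathrm N_{E/F}\mathfrak a$, and lower left entry in $(\mathrm N_{E/F}\mathfrak a)^{-1}$. It acts unitarily through $\rho$ on functions $f$ on $\mathfrak a^{-1}\Lambda^\vee/\mathfrak a^{-1}\Lambda$. Call a series
$$\Phi(\tau,\alpha,\beta;f)=\sum_{t,u,\mu}f(\mu)\,b(t,u,\mu;v)\,e_{t,u}$$
a *Jacobi form* if it converges and
$$\Phi(\gamma\tau,(\alpha,\beta)\gamma^{-1};\rho(\gamma)f)=j(\gamma,\tau)^n\,\Phi(\tau,\alpha,\beta;f)\qquad(\gamma\in\Gamma_{\mathfrak a}).\tag{4.1}$$
The basic example, for fixed $x$, is the Kudla–Millson theta function with characteristics
$$\sum_yf(y)\,\varphi(\sqrt v(y+x\alpha))\,e_{t(y),u(y)}.\tag{4.2}$$
It is a Jacobi form by Poisson summation, since the Kudla–Millson Schwartz form has weight $n$ [KM].

Now let $T_1$ be totally positive definite. We can write $[\mathcal Z(M_1)]^{\rm vir}$ as a rational combination of images of normal integral projective $S$-schemes $W$. Each $W$ is either vertical, or flat with generic fibre finite étale over that of $\mathcal Z(M_1)$. To obtain such schemes, add level structure at two primes and normalize. Let $\widehat{\operatorname{Pic}}(W)_{\mathbb R}$ be the group of real Cartier divisors with Green functions, modulo real principal ones.

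**Theorem 4.1.** *Let $\lambda$ be a linear form on $\widehat{\operatorname{Pic}}(W)_{\mathbb R}$ that is continuous on smooth functions. Then*
$$\Phi_\lambda=\sum_{t,u,\mu}f(\mu)\,\lambda\bigl(\mathcal L(t,u,\mu;v)|_W\bigr)\,e_{t,u}$$
*is a Jacobi form.*

We first prove two lemmas.

### 4.1. Degrees on curves

Let $P\to\mathcal Z(M_1)$ be either a smooth proper curve over $\overline{\mathbb F}_p$, or, in case (II), the spectrum of a ring of integers. After a finite cover, $L(P)$ is the module of special homomorphisms at the geometric generic point. Lemma 2.1 and (Ad) give
$$\begin{aligned}\deg\mathcal L(t,u,\mu;v)|_P={}&\sum_{y\in\mathfrak a^{-1}L(P)}\deg(\mathcal Q_v\otimes\mathfrak a^{-1})|_P\\&+\sum_{z\text{ closed}}\ \sum_{y\in\mathfrak a^{-1}(L_z\smallsetminus L(P))}i_z(P,Z(\mathfrak ay))\\&+\sum_{z\mid\infty}\ \sum_{y\in\mathfrak a^{-1}(\Lambda^\vee\smallsetminus L(P))}\xi(\sqrt v\,y)(z).\end{aligned}\tag{4.3}$$
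All sums are over $y$ of type $(t,u,\mu)$. For a vertical curve, $i_z$ is the intersection length and the last line is absent. For a horizontal curve, $\deg$ is the arithmetic degree and $i_z$ includes the factor $\log\#k(z)$.

Let $\Phi_P$ be the series with these coefficients. In the horizontal case we divide by the degree of $P$ over $S$. Let $h_P(\tau)$ be the corresponding series for $M_1=0$. Formally, $h_P(\tau)=\Phi_P(\tau,0,0)$.

**Lemma 4.2.** *If $h_P$ converges, so does $\Phi_P$.*

*Proof.* The first line of (4.3) contributes a convergent theta series to both. The remaining terms are nonnegative. They are unchanged by $y\mapsto y+x(u')$ for $u'$ in a suitable lattice in $U$. So their contribution to $\Phi_P$ is a finite sum of theta functions of $U$, each multiplied by a series in $q^\delta$. The coefficient of $q^\delta$ is at most the nonnegative part of the coefficient of $q^{\delta+(u,u)}$ in $h_P$, for a fixed representative $u$. ∎

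### 4.2. Singular forms

Fix a real place $\sigma'$. Let $\square=\det(\partial/\partial\boldsymbol\tau_{\sigma'})$ on $\mathfrak H_n$, and let $j'_\gamma$ be the $\sigma'$-factor of $j(\gamma,\boldsymbol\tau)$.

**Lemma 4.3.** *Let $G$ be a vector-valued function on $\mathfrak H_n$ that is holomorphic in $\boldsymbol\tau_{\sigma'}$ and has only singular Fourier coefficients. Suppose that*
$$G(\gamma\boldsymbol\tau)=(j'_\gamma)^n\,J_\gamma\,G(\boldsymbol\tau),$$
*where $J_\gamma$ is an invertible matrix independent of $\boldsymbol\tau_{\sigma'}$. Then $\square(j'_\gamma G)=0$. If the hypothesis holds for all $\gamma\in\mathrm{SU}_{n,n}(O_F)$, then $G=0$.*

*Proof.* We have $\square G=0$. Bol's identity for $\mathrm{SU}(n,n)$ [JV, Sh] states that
$$\square\bigl((j'_\gamma)^{1-n}\,G\circ\gamma\bigr)=(j'_\gamma)^{-1-n}\,(\square G)\circ\gamma .$$
This gives the first assertion.

The group $\mathrm{SU}_{n,n}(O_F)$ is Zariski dense in $\mathrm{SL}_{2n}(\mathbb C)$ under $\sigma'$. So the span of the polynomials $j'_\gamma$ contains $\det(\boldsymbol\tau_{\sigma'}-\tau_0)$ for every matrix $\tau_0$. At $\boldsymbol\tau_{\sigma'}=\tau_0$, the function $\square(\det(\boldsymbol\tau_{\sigma'}-\tau_0)G)$ equals $n!\,G$. ∎

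### 4.3. Proof of Theorem 4.1

**Step 1: vertical curves.** Let $P$ be a curve in characteristic $p$, and choose a large prime $\ell\ne p$. For any deeper level at $\ell$, the model $\mathcal X'$ over $S[1/\ell]$ is finite étale over $\mathcal X[1/\ell]$. So it is smooth and proper. The kernel of restriction from $\operatorname{Pic}(\mathcal X')$ to the generic fibre is generated by connected components of fibres. Hence the degree on any vertical curve factors through the Picard group of the generic fibre.

By (Q1), the degrees of special divisors on such a curve therefore form a modular form. This holds with an arbitrary Schwartz function at $\ell$. In particular $h_P$ converges, and so does $\Phi_P$ by Lemma 4.2.

Lift $P$ compatibly to the tower of levels at $\ell$. The level structure takes $x$ to a map $x_\ell:M_1\to V_\ell$. Fix $\gamma\in\Gamma_{\mathfrak a}$, and take $\alpha,\beta\in m\mathbb Z[1/\ell]M_1$ with $m$ sufficiently divisible. Let $\psi_\ell$ be the standard character of $\mathbb Q_\ell$, and define the Heisenberg operator at $\ell$ by
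$$(\mathsf H_{\alpha,\beta}f)(y)=f(y-x_\ell\alpha)\,\psi_\ell\bigl(-\operatorname{Tr}_{E/\mathbb Q}(y_\ell-\tfrac12x_\ell\alpha,\,x_\ell\beta)\bigr).$$

Translation by $x(\alpha)$ does not change any term of (4.3), because $\ell$ is invertible on $P$. Therefore $\Phi_P(\tau,\alpha,\beta;f)$ is the degree of the series of special divisors attached to $\mathsf H_{\alpha,\beta}f$. The degree is computed on the lift of $P$ to a sufficiently deep level, and divided by the degree of that lift.

The defining property of the Weil representation is
$$\rho(\gamma)\,\mathsf H_{\alpha,\beta}=\mathsf H_{(\alpha,\beta)\gamma^{-1}}\,\rho(\gamma).$$
So (4.1) holds at these points $(\alpha,\beta)$. They are dense in $U_{\mathbb R}^2$, so (4.1) holds everywhere.

If $W$ is vertical, then $\operatorname{Pic}(W)_{\mathbb R}$ is the finite-dimensional space of numerical classes, since the ground field is finite. Its dual is spanned by curves. This proves the theorem for vertical $W$.

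**Step 2: functionals that vanish on constants.** Let $W$ be horizontal. Let $\mathcal N\subset\widehat{\operatorname{Pic}}(W)_{\mathbb R}$ consist of the classes with trivial generic fibre and zero curvature. They are represented by vertical divisors with locally constant Green functions. Let $W\to S'$ be the Stein factorization. Only finitely many of its fibres are reducible, so $\mathcal N$ is finite-dimensional.

A vertical real Cartier divisor of degree zero on all vertical curves is a combination of fibres. Indeed, subtract a multiple of a fibre so that the divisor is effective there and omits one component. If it is still nonzero there, connectedness gives a curve in the fibre that meets its support without lying in it. That curve has positive degree.

By Dirichlet's theorem, $\widehat{\operatorname{Pic}}(S')_{\mathbb R}$ is zero in case (I), and is spanned by $a(1)$ in case (II). So if $\lambda(a(1))=0$, we may subtract from $\lambda$ a combination of degrees on vertical curves and assume that $\lambda(\mathcal N)=0$. Using the Green operator on $W(\mathbb C)$, we can then write
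$$\lambda=\lambda_1(\text{generic fibre})+\lambda_2(\text{curvature}),$$
with $\lambda_2$ a current.

The series of curvatures is the restriction of (4.2) to $\mathbb D_x$. For the generic fibre we may work over $\mathbb C$. Write $y=x(u)+y'$ with $y'\in x^\perp$. The restriction of $\mathcal O(\mathbb D_y)$ to $\mathbb D_x$ is the special divisor of $y'$ if $y'\ne0$, and is $\mathcal Q$ if $y'=0$. So the series is a finite sum of theta functions of $U$ times series of special divisors for $\mathrm U(x^\perp)$. It is a Jacobi form by (Q1) for $x^\perp$. If $\dim x^\perp=1$, the Picard group is zero and there is nothing to prove.

Thus $\Phi_\lambda$ is a Jacobi form whenever $\lambda(a(1))=0$. This completes case (I).

From now on assume (II). We have shown that $\Phi_P-\Phi_{P'}$ is a Jacobi form whenever $P,P'$ are horizontal curves through the same connected component of the generic fibre of $\mathcal Z(M_1)$. We have also shown that it suffices to treat one $P$ on each component.

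**Step 3: $n=2$ and $M_1=0$.** We first check that $h_P-h_{P'}$ is modular for all $P,P'$. The generic fibre is the product of a zero-dimensional Shimura variety, which parametrizes $A_0$, with the Shimura variety of $\mathrm U(V)$. The twists $(A_0,A)\mapsto(\mathfrak b\otimes A_0,\mathfrak b\otimes A)$ coming from the centre act transitively on the first factor. The group $\mathrm{Gal}(\overline{\mathbb Q}/E)$ acts transitively on the components of the second factor: the reciprocity map is $b\mapsto(b/\bar b)^{\pm1}$, which is onto by Hilbert 90. Neither operation changes (4.3). So $h_P$ is independent of $P$ modulo modular series.

Choose a totally positive $t_1\in F$ represented by $\Lambda$. Take $M=O\oplus\mathfrak a$ and put
$$G(\boldsymbol\tau)=\sum_{T_{11}=t_1}\Bigl(\widehat{\deg}\,\widehat Z(M,T;\mathbf v)\,q^T-\kappa\,\mathcal E'_{M,T}(\boldsymbol\tau)\Bigr).$$
By (Q2), only singular $T$ contribute. These form finitely many orbits under the upper unipotent subgroup of $\mathrm{GL}(M)$. So $G$ converges, by (3.1).

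The stack $\mathcal Z(O,t_1)$ is a nonempty horizontal curve by Lemma 2.1. Proposition 3.2 and (4.2) give
$$G=e(t_1\tau_1)\sum_Pm_P\Phi_P+G_0,\qquad m_P>0,\tag{4.4}$$
where $G_0$ converges and is $\Gamma_{\mathfrak a}$-invariant of weight $2$. In particular $\sum m_P\Phi_P$ converges.

Differentiate (4.3) with respect to $v_\sigma$. This shows that $\bar\partial_\sigma(e(t_1\tau_1)\Phi_P)$ is a linear combination of the forms
$$e(t_1\tau_1)\sum_{y\in\mathfrak a^{-1}\Lambda}e^{-v_\sigma R(y+x\alpha)}\,e_{t(y),u(y)}\,\frac{d\bar\tau_\sigma}{v_\sigma},$$
one for each complex point of $P$ above $\sigma$. The sum over $y$ is Siegel's theta function, which has weight $(1,1)$ at $\sigma$. So these forms are invariant of weight $2$, and hence so is $\bar\partial_\sigma G$.

Choose $\sigma'\neq\sigma$. By (2.5), the form $\bar\partial_\sigma G$ is holomorphic in $\boldsymbol\tau_{\sigma'}$. Apply Lemma 4.3 to an element $\gamma\in\Gamma_{\mathfrak a}$ with $c_\gamma\ne0$:
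$$0=\square\bigl((c_\gamma\tau+d_\gamma)_{\sigma'}\,\bar\partial_\sigma G\bigr)=2\pi i\,\sigma'(c_\gamma t_1)\,\bar\partial_\sigma G.$$
So $G$ is holomorphic. Its coefficients are therefore constants $\varepsilon(u)$, indexed by $u$ in a lattice in $E$. They are periodic in $u$, by invariance under the unipotent subgroup.

Put $\alpha=\beta=0$ in (4.4). We find that $h_P$ converges, and that modulo modular series of weight $2$ it equals
$$\theta_{t_1}(\tau)=\Bigl(\sum m_P\Bigr)^{-1}\sum_u\varepsilon(u)\,q^{t_1u\bar u}.$$
This is a binary theta series, so it has weight $1$ on a congruence subgroup.

By the Hasse principle, $V$ represents every totally positive element of $F$. So we can repeat the argument with some $t_1'\notin t_1\mathrm N_{E/F}E^\times$. The difference $\theta_{t_1}-\theta_{t_1'}$ has both weight $1$ and weight $2$, so it is zero. The two series have only the exponent $0$ in common. Hence $\theta_{t_1}$ is a constant of weight $1$, and so it vanishes. Therefore $h_P$ is modular.

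**Step 4: the general case.** Self-dual lattices are locally hyperbolic at every finite place. By the product formula, totally positive definite ones exist in every rank divisible by $4$. Let $\Lambda_0$ be one, and let $P=(A_0,A)$ be a horizontal curve. Then
$$P\times\Lambda_0:=\bigl(A_0,\ A\times(\mathfrak e\Lambda_0\otimes_OA_0)\bigr)$$
is a point of the generic fibre of the model of rank $n+\operatorname{rk}\Lambda_0$. It extends to that model by properness, and the extension is the product abelian scheme.

Over every base its module of special homomorphisms is $L\oplus\Lambda_0$, and its bundle $\mathcal Q$ is that of $P$. Write $\theta_{\Lambda_0}$ for the theta function of $\mathfrak a^{-1}\Lambda_0$. It has weight $\operatorname{rk}\Lambda_0$ for $\Gamma_{\mathfrak a}$. Formula (4.3) gives
$$\Phi_{P\times\Lambda_0}=\begin{cases}\theta_{\Lambda_0}(\tau)\,\Phi_P&\text{if }x(M_1)\subset L(P),\\ \theta_{\Lambda_0}(\tau,x\alpha,x\beta)\,h_P&\text{if }x(M_1)\subset\Lambda_0.\end{cases}\tag{4.5}$$

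We claim that $\Phi_P$ is a Jacobi form under the following assumption at one complex point of $P$:

> $(*)$ The space $V'=x(M_1)^\perp$ has dimension at least $3$, and $V'\cap\Lambda$ contains a self-dual plane locally at every finite place.

By the Hasse principle, $V'$ contains a plane $V_1$ that is indefinite at one real place and split at all finite places. By Witt's theorem, at each finite place $w$ there is $g_w\in\mathrm U(V'_w)$ such that $g_wV_{1,w}\cap\Lambda_w$ is self-dual. We can take $g_w=1$ for almost all $w$. We can also arrange $\det g_w=1$, by modifying $g_w$ on the complement of $V_1$.

By strong approximation for $\mathrm{SU}(V')$, we may therefore assume that $\Lambda_1=V_1\cap\Lambda$ is self-dual. Then $\Lambda=\Lambda_1\oplus\Lambda_0$, where $\Lambda_0$ is totally positive definite, self-dual, and contains $x(M_1)$. Hence the image of $\mathbb D_x$ contains a point $P_1\times\Lambda_0$, with $P_1$ an algebraic point of the model of rank $2$. The claim follows from the second line of (4.5) and Steps 2 and 3.

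For $M_1=0$ and $n\ge6$, assumption $(*)$ holds. So $h_P$ is always modular, and $\Phi_P$ always converges by Lemma 4.2.

For arbitrary $M_1$, take $\Lambda_0$ of rank $4$. Then $(*)$ holds for $P\times\Lambda_0$. By the first line of (4.5), the product $\theta_{\Lambda_0}\Phi_P$ is a Jacobi form of weight $n+4$. Since $\theta_{\Lambda_0}$ is holomorphic and nonzero and $\Phi_P$ is continuous, $\Phi_P$ is a Jacobi form of weight $n$. ∎

## 5. Convergence

### 5.1. A uniform Hecke bound

**Lemma 5.1.** *Fix $\Gamma=\Gamma_{\mathfrak a}$, a lattice $\mathfrak l\subset F$, and real numbers $k_0$ and $A_0\geq0$. There are constants $B_0,C,A$ with the following property.*

*Let $J$ be a finite set and $h=h^++h^-:\mathfrak H_1\to\mathbb C^J$ a continuous function such that $\mathrm N(v)^{k_0/2}\|h(\tau)\|$ is $\Gamma$-invariant. Suppose that*
$$h^+_i=\sum_{\delta\in\delta_i+\mathfrak l,\ \delta\ge0}b_i(\delta)\,q^\delta\qquad(i\in J)$$
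*are convergent holomorphic series. Suppose also that, for some $\Xi>0$,*
$$\|h^-(\tau)\|\le\Xi\,H(v)^{A_0},\qquad |b_i(\delta)|\le\Xi\quad\text{whenever }\operatorname{Tr}\delta\le B_0.$$
*Then $|b_i(\delta)|\le C\,|J|\,\Xi\,(1+\operatorname{Tr}\delta)^A$ for all $i$ and $\delta$.*

*Proof.* Choose a proper continuous function $Y\ge1$ on $\Gamma\backslash\mathfrak H_1$ that equals $\mathrm N(\operatorname{Im}\tau)$ in standard coordinates near each cusp. Then $1+\log Y$ is comparable to one plus the distance to a base point. So $Y(\tau)\le CH(v)^A$, and every orbit contains a point with $H(v)\le CY^A$. Let $\mathsf m(y)$ be the maximum of $\mathrm N(v)^{k_0/2}\|h\|$ on $\{Y\le y\}$.

Consider a point deep in a cusp, with cusp coordinates $(x_l+iy_l)_l$. Since $d\ge2$, it is the centre of the holomorphic disc
$$\zeta\mapsto\bigl(x_1+iy_1(1+\zeta)^2,\ x_2+iy_2(1-\zeta)^2,\ x_3+iy_3,\dots\bigr),\qquad|\zeta|\le\tfrac14.$$
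This disc has bounded hyperbolic diameter. We have
$$\operatorname{Re}\bigl((1+\zeta)^2\bigr)\operatorname{Re}\bigl((1-\zeta)^2\bigr)\le(1-|\zeta|^2)^2.$$
So on the boundary of the disc, $Y$ is at most $(15/16)^2$ times its value at the centre.

Move the centre by $\Gamma$ so that $H(v)\le CY^A$, and apply the maximum principle to $\|h^+\|$ on the disc. For $y$ at least some constant $y_0$, this gives
$$\mathsf m(y)\le C\,\mathsf m\bigl((15/16)^2y\bigr)+C\,\Xi\,y^A.$$
By iteration, $\mathsf m(y)\le C(\mathsf m_0+\Xi)y^A$, where $\mathsf m_0=\mathsf m(y_0)$. Hence $\|h^+(\tau)\|\le C(\mathsf m_0+\Xi)H(v)^A$. Parseval's identity at $v=(1/l,\dots,1/l)$ yields
$$\Bigl(\sum_i\sum_{\operatorname{Tr}\delta\le l}|b_i(\delta)|^2\Bigr)^{1/2}\le C(\mathsf m_0+\Xi)\,l^A\qquad(l\ge1).\tag{5.1}$$

Now evaluate the series on a fixed compact set that covers $\{Y\le y_0\}$. We get
$$\mathsf m_0\le C_{B_0}|J|\,\Xi+C(\mathsf m_0+\Xi)\sum_{l>B_0}l^{A+d}e^{-cl}.$$
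Choose $B_0$ so that the coefficient of $\mathsf m_0$ on the right is at most $\frac12$. Then $\mathsf m_0\le C|J|\Xi$, and (5.1) finishes the proof. ∎

### 5.2. Growth of the coefficients

For a totally positive definite lattice $(M,T)$, let $\Delta(M)$ be its covolume for the form $\operatorname{Tr}_{F/\mathbb Q}T$. Only forms with values in a fixed fractional ideal give nonzero classes, and we consider only these. We use three consequences of Minkowski's theorems, for lattices of rank $r$.

1. The covolume $\Delta$ is bounded below, and only finitely many isometry classes have bounded covolume.
2. Each lattice is isometric to a member of a fixed finite list of lattices in $E^r$, equipped with a form satisfying $\|T\|\le C\Delta^A$.
3. Each lattice is $M_1\oplus\mathfrak a$, with $\mathfrak a$ in a fixed set of ideal class representatives and $\Delta(M_1)\le C\Delta(M)^{1-1/r}$.

For the third, take $M_1$ to be the annihilator of a shortest vector in the dual lattice. Let $T^{-1}$ denote the metric on $M^\vee$ dual to $T$.

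**Proposition 5.2.** *For every smooth functional $\lambda$ on $\widehat{\mathrm{CH}}{}^r_{\mathcal D}$ there are $C,A$ such that*
$$|\lambda\widehat Z(M,T,\mu;T^{-1})|\le C\,\Delta(M)^A$$
*for all totally positive definite lattices of rank $r$. Moreover, for a fixed lattice $M\subset E^r$ and all totally positive semidefinite $T$,*
$$|\lambda\widehat Z(M,T,\mu;\mathbf v)|\le C(\|T\|+H(\mathbf v))^A.\tag{5.2}$$

*Proof.* We use induction on $r$; the case $r=0$ is trivial.

First let $T\ge0$ be degenerate. Both terms of (2.4), composed with $\lambda$, give smooth functionals in smaller codimension. The constant $e_0$, the covolume $\Delta(M/M_0)$, and the ratio between the metrics $\mathbf v$ and $T^{-1}$ on $(M/M_0)^\vee$ are polynomially bounded in $\|T\|+H(\mathbf v)$. So (5.2) for degenerate $T$ follows from the induction hypothesis, property 2 and (3.1). For nondegenerate $T$, it follows from the first assertion and (3.1).

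It remains to prove the first assertion. Let $\mathsf B(X)$ be the maximum of its left side over all $\mu$ and all lattices with $\Delta\le X$. This is finite by property 1.

Take such a lattice and decompose it as in property 3. Put $\Delta_1=1+\Delta(M_1)$, and choose coordinates on $M_1$ as in property 2. Fix $\mu_1$, and consider all extensions $T$ of $T_1$ to $M_1\oplus\mathfrak a$. Put
$$b(\delta,u,\mu;v)=\lambda\bigl(\hat c_1(\mathcal L(t,u,\mu;v))\cap([\mathcal Z(M_1)]^{\rm vir},0)\bigr).$$
By Theorem 4.1, these are the coefficients of a Jacobi form $\Phi$.

*Theta decomposition.* Use Proposition 3.2 with $\mathbf v_1=1$ and $\alpha=-u$. Its other two terms are invariant under the automorphisms $y\mapsto y+x(u')$, for $u'\in|D|\,\mathfrak a^{-1}M_1$. So $b$ is periodic in $u$. Let $J$ be the set of pairs $(u,\mu)$ modulo these periods. Then $|J|\le C\Delta_1^A$, and we can choose representatives $u$ with bounded coordinates. Put
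$$h_{u,\mu}(\tau)=\sum_\delta b(\delta,u,\mu;v)\,q^\delta .$$
Here $\delta$ runs over a coset of a fixed lattice in $F$.

The function $\|\Phi\|^2$ is periodic in $(\alpha,\beta)$. Average it first over $\beta$, by Parseval's identity, and then over $\alpha$, by a Gaussian integral. Its mean is a constant times $\mathrm N(v)^{1-r}\|h(\tau)\|^2$. By (4.1) and the unitarity of $\rho$, the function $\mathrm N(v)^{n-r+1}\|h\|^2$ is $\Gamma_{\mathfrak a}$-invariant.

*The non-holomorphic part.* For $\delta\ge0$, Proposition 3.2 together with (2.1), (2.3) and (3.1) gives
$$|b(\delta,u,\mu;v)-\lambda\widehat Z(T;1)|\le C(\Delta_1+\operatorname{Tr}\delta+H(v))^A.\tag{5.3}$$
If $\delta\neq0$, the same bound holds with the metric $T^{-1}$ in place of $1$.

If $\delta\not\ge0$, then $b=\int\sum_{(x,y)}\xi(\sqrt v\,y)\,\delta_{\mathbb D_x}\wedge\chi$. By (2.3), at most $C\Delta_1^A$ of the $\mathbb D_x$ meet $\mathcal F$. On $\mathbb D_x$ put $y'=y-x(u)$, a vector of norm $\delta$. Then $\delta_\sigma<0$, and
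$$R(y)=R(y')\ge4\pi|\delta_\sigma|\ge c\,(\Delta_1+\|y'\|)^{-A},$$
because the denominator of $\delta$ is at most $C\Delta_1^A$. Now use $\xi\le e^{-R}/R$ and (2.2). They bound $\sum_{\delta\not\ge0}|b\,q^\delta|$ by a Gaussian sum, and hence by $C(\Delta_1+H(v))^A$.

So if we put $h^+_{u,\mu}=\sum_{\delta\ge0}b(\delta,u,\mu;1)q^\delta$, then
$$\|h-h^+\|\le C\Delta_1^AH(v)^A .$$
All these constants are independent of $M_1$.

*The recursion.* Apply Lemma 5.1. An extension with $\delta\gg0$ has covolume comparable to $\Delta(M_1)\mathrm N(\delta)$. So the extensions with $\delta\geq0$ and $\operatorname{Tr}\delta\le B_0$ are either degenerate or have covolume at most $C\Delta_1$. By (5.3) and the degenerate case of (5.2), we may take
$$\Xi=C\Delta_1^A\bigl(1+\mathsf B(C\Delta_1)\bigr).$$
For our original lattice, multiplying $\mathfrak a$ by a unit makes $\operatorname{Tr}\delta\le C\,\mathrm N(\delta)^{1/d}\le CX$. Lemma 5.1 and (5.3) now give, for $X\geq2$,
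$$\mathsf B(X)\le CX^A\bigl(1+\mathsf B(CX^{1-1/r})\bigr).$$
For large $X$ we have $CX^{1-1/r}\le X^{1-1/(2r)}$. Iterating, and summing the geometric series of exponents, gives $\mathsf B(X)\le CX^A$. ∎

**Corollary 5.3.** *For every smooth functional $\lambda$, the series $\lambda\widehat\Theta_r$ converges to a smooth function.*

*Proof.* The terms with $T\ge0$ are controlled by (5.2).

For other $T$, the class is $a(\sum_xg(x'_{\mathbf v})\Omega^m)$, where $x'$ is the map induced on $M/M_0$ and $m=\operatorname{rk}M_0$. The nonzero eigenvalues of $T(x)$ have absolute value at least $c(1+\|x\|)^{-A}$, since $T(x)$ has bounded denominators. So (2.1) and (2.2) bound the sum of all these terms by $C\sum_x(1+\|x\|)^Ae^{-c\|x\|^2}$, locally uniformly in $\mathbf v$.

By Lemma 3.1, the derivatives of the coefficients in $\mathbf v$ are sums of Schwartz functions of $x$. Their contributions satisfy the same Gaussian bound. ∎

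## 6. Proofs of the theorems

### 6.1. Proof of Theorem A

Let $\lambda$ be a smooth functional. We show that $\lambda\widehat\Theta_r$ is modular. The group $\mathrm{SU}_{r,r}(O_F)$ is generated by its Siegel parabolic subgroup and the lower right $\mathrm{SL}_2(O_F)$. This is classical; see [HO], and [Ra] for this formulation.

Equivariance under translations holds because the class map is compatible with the forms. Equivariance under the Levi subgroup holds because Definition 2.2 is invariant under isomorphisms.

For $\mathrm{SL}_2(O_F)$, Corollary 5.3 allows us to treat each Fourier–Jacobi coefficient separately. Write $O^r=M_1\oplus O$. Suppose first that $T_1$ is nondegenerate. Proposition 3.2 writes the coefficient as a sum of two series.

- The first is a Jacobi form by Theorem 4.1. It is zero unless $T_1$ is totally positive definite.
- The second is obtained by integrating (4.2) against $g(x_{\mathbf v_1})\wedge\chi$ and summing over $x$. It satisfies (4.1) for each $\mathbf v_1$.

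Since $\mathrm{SL}_2$ fixes $\tau_1$, the coefficient transforms as required.

Now suppose that $T_1$ has radical $M_0\ne0$. Only forms $T$ whose radical contains $M_0$ contribute, because all the spaces $L\otimes\mathbb Q$ and $V$ are anisotropic. For these, multiplicativity gives $\widehat Z(M)=\hat c(M_0)\cap\widehat Z(M/M_0)$. The metric on $M_0^\vee$ depends only on $\mathbf v_1$. So (2.4) reduces us to the nondegenerate case, for $M_1/M_0$ and two other smooth functionals. Hence $\lambda\widehat\Theta_r$ is modular.

It remains to obtain the stated decomposition. By Hodge theory there is a continuous operator $\mathcal G$ on forms, with image orthogonal to the harmonic forms, such that $\omega-dd^c\mathcal G\omega$ is harmonic for every closed $(r,r)$-form $\omega$. Put
$$\Pi(z)=z-a(\mathcal G\operatorname{curv}z).$$
This is a projection onto the Arakelov subgroup, consisting of the classes with harmonic curvature. It sends $a(\eta)$ to $a$ of the harmonic part of $\eta$.

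The curvature of $\widehat\Theta_r$ is the Kudla–Millson theta series. So $\vartheta=\mathcal G\operatorname{curv}\widehat\Theta_r$ is modular [KM].

For any linear form $\lambda$ on the Arakelov subgroup, $\lambda\circ\Pi$ extends to a smooth functional. So $\lambda\Pi\widehat\Theta_r$ is modular. If $\lambda$ kills the finite-dimensional image of the harmonic forms, this function is holomorphic, by Lemma 3.1. Holomorphic modular forms of given weight and type form a finite-dimensional space.

Hence the functions $\lambda\Pi\widehat\Theta_r$, for all $\lambda$, span a finite-dimensional space. Equivalently, the coefficients of $\Pi\widehat\Theta_r$ span a finite-dimensional space. Choosing a basis $z_1,\dots,z_m$ of the latter gives the theorem. ∎

### 6.2. Proof of Theorem B

Put $G=\widehat{\deg}\,\widehat\Theta_n-\kappa\,\mathcal E'(\cdot,0)$. By Theorem A, it is a smooth modular function of weight $n$ for $\mathrm{SU}_{n,n}(O_F)$. By (Q2), it has only singular Fourier coefficients.

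Fix a real place $\sigma$ and choose $\sigma'\ne\sigma$. By (2.5), the vector-valued function $\bar\partial_\sigma G$ is holomorphic in $\boldsymbol\tau_{\sigma'}$. It satisfies the hypotheses of Lemma 4.3, so it vanishes.

This holds for every $\sigma$, so $G$ is holomorphic. A second application of Lemma 4.3 gives $G=0$. ∎
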